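\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{conj}{Conjecture PC}
\newtheorem*{cond}{Condition A}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\bz}{\boldsymbol\zeta}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\bG}{\boldsymbol\Gamma}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\w}{\mathbf w}
\newcommand{\bt}{\mathbf t}
\newcommand{\e}{\mathbf e}
\newcommand{\I}{\mathbf I}
\newcommand{\tm}{\widetilde{\mathbf m}}

\begin{document}
\title{A Computational Threshold for Sparse Estimation of\\ Generalized Linear Models via Planted Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether any efficient method can match best subset selection in a generalized linear model (GLM) with $p$ independent Gaussian predictors, of which $k=p^{\alpha}$ are active. Let $R^2$ be the fraction of the variance of the linear predictor that the response explains. We prove that no polynomial-time estimator has nonvanishing correlation with the true coefficients when $n=ck\log p$ and $c<(2-3\alpha)/R^2$. The assumption is the partite planted clique conjecture, extended to parts of slightly unequal sizes. Marginal screening succeeds when $c>(2-2\alpha)/R^2$, so the constant is exact in the limit $\alpha\to0$. In that limit, subset search needs strictly fewer observations. The result covers linear, logistic, probit, gamma and negative binomial regression at every fixed signal strength.
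\end{abstract}

\section{Introduction}

Consider $n$ independent observations $(y_i,\x_i)$ with $\x_i\sim N(\mathbf 0,\I_p)$. The response has a known conditional density $f(y\mid z)$, with respect to some fixed measure, given the linear predictor $z=\x^T\bb$. We absorb the intercept and the signal strength into $f$ and study the simplest sparse coefficient vector,
\begin{equation}\label{model}
\bb=\mathbf 1_S/\sqrt k,\qquad S\text{ a uniformly random $k$-subset of }\{1,\dots,p\}.
\end{equation}
A lower bound for this case applies to every class of coefficient vectors that contains it. Throughout, $p\to\infty$ with
\[
k=p^{\alpha+o(1)},\qquad n=\lfloor c\,k\log p\rfloor,
\]
where $f$, $\alpha\in(0,1)$ and $c>0$ are fixed. Write $m(y)=E(z\mid y)$ and $R^2=E\,m(y)^2$, and let $J$ be the mutual information between $z$ and $y$. In linear regression, $R^2$ is the usual coefficient of determination.

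Best subset selection (BSS) maximizes the likelihood over every support of a given size, and an information criterion then chooses the size. Much of the literature on sparse estimation seeks a cheaper substitute. LASSO (Tibshirani, 1996) and SCAD (Fan and Li, 2001) change the penalty. The MIC method of Su et al.\ (2016) keeps the penalty of BIC and smooths the $\ell_0$ norm; those authors work in fixed dimension and name $p\gg n$ as a direction for further work. Behind all these proposals lies one question: can the statistical performance of BSS be had in polynomial time?

For linear regression, a precise answer has been conjectured. Exhaustive search recovers almost all of $S$ from about $k\log(p/k)/J$ observations (Scarlett and Cevher, 2017; Reeves, Xu and Zadik, 2019). Known efficient methods need about $2k\log(p/k)/R^2$ or more; see Wainwright (2009) for LASSO. Gamarnik and Zadik (2017) asked for the complexity of the problem between the two thresholds and found an obstruction to local search. Bandeira et al.\ (2022) and Arpino and Venkataramanan (2023) showed that low-degree polynomials fail in related testing problems.

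Those results concern restricted families of algorithms. Reductions apply to all efficient algorithms, but the ones we know of address other models. They use badly conditioned designs (Zhang, Wainwright and Jordan, 2014; Buhai, Ding and Tiegel, 2024), or independent designs where $\bb$ is not identifiable (Gupte, Vafa and Vaikuntanathan, 2024), or mixed or corrupted responses (Brennan and Bresler, 2020). The ordinary model is delicate because its two thresholds differ only by a constant factor. A reduction that loses even a logarithm proves nothing about it.

In this article, we give a reduction from planted clique to model (\ref{model}). It rules out all polynomial-time estimation when $c<(2-3\alpha)/R^2$. The result has three notable features. First, it concerns the independent Gaussian design itself, at any signal strength. Second, it yields the exact constant $2/R^2$ as $\alpha\to0$, although the hardness assumption contains no constant. Third, one formula covers the linear model and a range of other GLMs.

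The limitations should be stated at once. We assume the partite planted clique conjecture for parts whose sizes may differ by a subpolynomial factor, and we do not derive this from the version with equal parts. For fixed $\alpha$, our upper and lower bounds differ by the factor $(2-2\alpha)/(2-3\alpha)$. Poisson regression with the log link is not covered.

Section 2 presents the assumption and the reduction. Section 3 states the asymptotic results, Section 4 evaluates the thresholds, and Section 5 discusses what remains open. Proofs are in the Appendix.

\section{Reducing Planted Clique to Sparse GLM}

Given the responses, the active columns of the design differ from noise in two ways. Their mean is shifted, and they are negatively correlated, because their sum must fit the responses. Below the screening threshold, the shift can be concealed among the inactive columns. The main task is to create the negative correlation without knowing which columns are active. We generate the active columns sequentially, as a Gaussian bridge, and use the edges of a hidden clique to carry the running sum from each step to the next.

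\subsection{Planted Cliques with Unequal Parts}

Divide $N$ vertices into known parts of sizes $N_1,\dots,N_L$. Under $P_0$, vertices in different parts are joined independently with probability $1/2$. Under $P_1$, one vertex is also chosen uniformly and independently from each part, and all chosen vertices are joined to one another. Put
\[
\Lambda=\sum_{j=1}^L 1/N_j ,
\]
the expected overlap of two independently chosen cliques.

\begin{conj}
If $N_j=N^{1/2+o(1)}$ uniformly in $j$ and $\Lambda\to0$, then every test computed by circuits of size polynomial in $N$ satisfies $P_1(\mathrm{reject})-P_0(\mathrm{reject})\to0$.
\end{conj}

For equal parts, $\Lambda=L^2/N$ and the condition reads $L=o(\sqrt N)$. This is the regime of the partite planted clique conjecture of Brennan and Bresler (2020). We use the conjecture only when $\Lambda\le(\log N)^{-1/2}$.

By the usual low-degree criterion, unequal parts are at least as hard as equal parts with the same $L$ and $\Lambda$. To see this, let $a(s,d)$ count the graphs on $s$ labelled vertices with at most $d$ edges and no isolated vertex. Expand the likelihood ratio in products of $\pm1$ edge variables. Its component of degrees $1,\dots,d$ has squared $L^2(P_0)$ norm
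\[
\sum_{s\ge2}a(s,d)\sum_{j_1<\dots<j_s}\frac1{N_{j_1}\cdots N_{j_s}}
\ \le\ \sum_{s\ge2}a(s,d)\binom Ls\Big(\frac\Lambda L\Big)^s .
\]
The bound is Maclaurin's inequality, and equal parts attain it.

\subsection{A Gaussian Bridge}

Call a pair $(z,y)$ \emph{regular at radius $\varrho$} if $f(y\mid z)>0$ and $f(y\mid\cdot)$ extends holomorphically to the disc $|w-z|<\varrho$, with $|f(y\mid w)/f(y\mid z)-1|\le1/10$ there.

\begin{cond}
For some constant $A>0$, the random pair $(z,y)$ is regular at radius $(\log n)^{-A}$ with probability $1-o(1/n)$.
\end{cond}

Section 3.2 checks this for the standard models. Set $\eta=(\log n)^{-A-3}$ and $\sigma^2=\eta^2/(1-\eta^2)$.

\begin{lem}\label{component}
Under Condition A there is a pair $(\zeta,\tilde y)$, with $|\zeta|\le\log n$, such that $(\zeta+\eta g,\tilde y)$ is within total variation $o(1/n)$ of $(z,y)$. Here $g\sim N(0,1)$ is independent of the pair. Moreover, $\tilde m(\tilde y)=E(\zeta\mid\tilde y)$ satisfies $E\,\tilde m(\tilde y)^2\le R^2+o(1)$.
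\end{lem}

We drop the tilde on $y$ and work with a \emph{surrogate model}. In each row, $(\zeta,y)$ is as in Lemma \ref{component}, and
\begin{equation}\label{surrogate}
\x\mid(\zeta,y)\ \sim\ N\{\zeta\bb,\ \I-(1-\eta^2)\bb\bb^T\}.
\end{equation}
The full surrogate data set is within total variation $o(1)$ of the true one. With $t=(1+\sigma^2)\zeta$, the law (\ref{surrogate}) is that of a standard normal vector conditioned on $\x^T\bb+\sigma g=t$.

Split $S$ into groups of sizes $B_0,\dots,B_K$, and put
\[
b_j^2=B_j/k,\qquad r_j=\sigma^2+\sum_{i\ge j}b_i^2 .
\]
Let $\bu_j\in\mathbb R^n$ be the sum of the columns in group $j$, divided by $\sqrt{B_j}$. Let $\y,\bz,\bt$ collect the $n$ values of $y,\zeta,t$. Given $\y,\bt,\bu_0,\dots,\bu_{j-1}$, the vector $\bu_j$ is normal with mean $b_j(\bt-\sum_{i<j}b_i\bu_i)/r_j$ and covariance $(1-b_j^2/r_j)\I$.

The reduction will know $\y$ and $\bu_0$, so we center with respect to them. Define
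\[
\bar\bt=E(\bt\mid\y,\bu_0),\qquad \bk=(\bar\bt-b_0\bu_0)/r_1,\qquad \bv_j=\bu_j-b_j\bk .
\]
For $j\ge1$, the conditional law becomes
\begin{equation}\label{bridge}
\bv_j\sim N\Big\{\frac{b_j}{r_j}\mathbf h_j,\ \Big(1-\frac{b_j^2}{r_j}\Big)\I\Big\},
\qquad \mathbf h_j=\bt-\bar\bt-\sum_{1\le i<j}b_i\bv_i .
\end{equation}

\subsection{Graded Part Sizes}

Carrying $\mathbf h_j$ through a random graph creates noise from every earlier vertex. We keep that noise small by making the early parts smaller than the later ones. Let
\[
\varepsilon=1-\tfrac32\alpha-\tfrac12cR^2,\quad \delta=\frac{\varepsilon^2}{100},\quad
\tau=k^{-1/2-\delta},\quad T=(\log k)^{3/4},\quad W=(\log k)^{2/3},
\]
and assume $\varepsilon>0$. Choose the group sizes from last to first. Start from $r_{K+1}=\sigma^2$, and set
\[
B_j=\lceil k\tau r_{j+1}^T\rceil,\qquad r_j=r_{j+1}+B_j/k .
\]
Stop as soon as the sizes add up to at least $k-2k^{1-\delta}$. This defines $K$, and group $0$ takes the remaining columns.

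The graph has \emph{main parts} $V_1,\dots,V_K$, of sizes $N_j=\lceil Wr_j/b_j^2\rceil$. We also divide the $n$ rows into $K_0=\lceil n/\sqrt k\rceil$ blocks of at most $\lceil\sqrt k\rceil$ rows. Each block has a \emph{key part} of size $N_0=\lceil\tau^{-1}(\log k)^{-4}\rceil$.

\begin{lem}\label{sizes}
For large $p$, we have $k^{1-\delta}\le B_0\le2k^{1-\delta}$ and, for $1\le j\le K$,
\begin{equation}\label{graded}
\tau k^{-o(1)}\le b_j^2\le4\tau,\qquad \frac{b_j^2}{r_j^2}\le4\tau,\qquad
\frac{b_j^2}{r_j^2}\sum_{1\le i<j}b_i^2N_i\le\frac{8W}{T-2}\to0 .
\end{equation}
The graph has $N=k^{1+2\delta+o(1)}$ vertices, every part has size $N^{1/2+o(1)}$, and $\Lambda\le(\log N)^{-1/2}$.
\end{lem}

\subsection{The Reduction}

We need two tools. The first turns edges into real variables, as in Ma and Wu (2015). Matching finitely many moments lets the planted mean stay constant. Let $\phi$ denote the standard normal density.

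\begin{lem}\label{kernel}
For each integer $M$ there are $\mu>0$, $C<\infty$ and probability densities $\phi_+,\phi_-$ with $\phi_++\phi_-=2\phi$ and the following property. If $Y\sim\phi_+$, $Y'\sim N(\mu,1)$ and $g\sim N(0,1)$ are independent, then the total variation distance between $sY+g$ and $sY'+g$ is at most $C|s|^{M+1}$.
\end{lem}

The second tool hides a sample from one law inside a larger sample from another.

\begin{lem}\label{padding}
Suppose $dQ/dP\le D$ on an event of $Q$-probability at least $1-\epsilon\ge1/2$, where $D\ge1$. Let $m_1\ge4Dm_0$. There is a random list of $m_1-m_0$ points with the following property. Appending it to an independent i.i.d.\ sample of size $m_0$ from $Q$, and shuffling, gives a law within total variation $m_0\epsilon+e^{-m_0/4}$ of $P^{m_1}$.
\end{lem}

Fix $M=\lceil9/\delta\rceil$ and the corresponding $\mu$. Given an estimator $\widehat\bb$ and a constant $\gamma\in(0,1)$, we test for a clique in five steps.

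\medskip\noindent\textbf{Step 1 (responses and keys).}
Draw $(\y,\bu_0)$ from the surrogate model. Put $\tm=(\tilde m(y_i))_{i\le n}$ and $\e=\tm/\|\tm\|$, with any unit vector used if $\tm=\mathbf 0$. For each key vertex $\omega$, draw the entries of $\bt$ on its block afresh from their law given $(\y,\bu_0)$. Let $\w(\omega)$ equal $\bt-\bar\bt$ on that block and zero elsewhere.

\medskip\noindent\textbf{Step 2 (the bridge).}
For vertices in different parts, draw $Y_{\omega'\omega}$ from $\phi_+$ if they are joined and from $\phi_-$ otherwise. For $j=1,\dots,K$ in turn, let $\omega'$ range over the key vertices and $V_1\cup\dots\cup V_{j-1}$. Put
\[
\lambda_j=\frac{b_j}{\mu r_j},\qquad \bG_j=\sum_{\omega'}\w(\omega')\w(\omega')^T .
\]
Stop without rejecting if $\lambda_j^2\|\bG_j\|>1/2$ or $\lambda_j\max_{\omega'}\|\w(\omega')\|>k^{-\delta/3}$. Otherwise, for each $\omega\in V_j$, set
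\begin{equation}\label{update}
\bv(\omega)=\lambda_j\sum_{\omega'}Y_{\omega'\omega}\w(\omega')+\boldsymbol\xi(\omega),
\qquad \w(\omega)=-b_j\bv(\omega),
\end{equation}
where the $\boldsymbol\xi(\omega)$ are independent $N\{\mathbf 0,(1-b_j^2/r_j)\I-\lambda_j^2\bG_j\}$. Completing a covariance with fresh noise in this way follows Brennan and Bresler (2020).

\medskip\noindent\textbf{Step 3 (columns).}
To the vectors $\bv(\omega)$ of part $V_j$, append the list from Lemma \ref{padding} with
\[
Q=N\{\mathbf 0,(1-b_j^2/r_j)\I\},\quad P=N(\mathbf 0,\I),\quad D=2,\quad m_0=N_j-1,\quad m_1=8N_j .
\]
Expand every vector $\bv$ of the enlarged part into $B_j$ \emph{candidate columns}
\[
\bk/\sqrt k+\bv/\sqrt{B_j}+\mathbf g_l-\bar{\mathbf g},\qquad l=1,\dots,B_j,
\]
where the $\mathbf g_l$ are fresh standard normal vectors with average $\bar{\mathbf g}$. Likewise form $B_0$ \emph{known columns} $\bu_0/\sqrt{B_0}+\mathbf g_l-\bar{\mathbf g}$.

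\medskip\noindent\textbf{Step 4 (trials).}
For each integer $\ell$ within $\log^2n+1$ of $\|\tm\|$, run $n$ independent trials of the following form. Put $\bar s=\ell/\sqrt k$, and call a number $s$ \emph{central} if $|s-\bar s|\le\vartheta=\sqrt{4\delta\log k}$.
\begin{enumerate}
\item[(a)] Draw $k$ independent $N(\bar s,1)$ values and discard the first $k-B_0$ central ones. The trial is void if there are too few. Replace the components along $\e$ of the known columns by the remaining $B_0$ values.
\item[(b)] Replace the component along $\e$ of each candidate column by an independent $N(\bar s,1)$ value conditioned to be central.
\item[(c)] Let $Q$ be the law of a $N(\bk/\sqrt k,\I)$ vector after replacement (b). Append the list from Lemma \ref{padding} with $P=N(\mathbf 0,\I)$ and
\[
D=6\exp(\bar s^2/2+|\bar s|\vartheta),\qquad m_0=8\sum_{j\ge1}N_jB_j,\qquad m_1=p-k .
\]
The trial is void if the lemma does not apply. Shuffle all $p$ columns to form $\mathbf X$.
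\end{enumerate}

\noindent\textbf{Step 5 (decision).}
In each trial, compute $\widehat\bb(\mathbf X,\y)$ and scale it to unit length. Let $\mathcal V$ contain each vertex $\omega\in V_j$, $1\le j\le K$, whose $B_j$ columns carry total squared coefficient at least $\gamma^2b_j^2/4$. Form the signed adjacency matrix of $\mathcal V$, with entries $\pm1$ between parts and $0$ within parts. Reject if its operator norm is at least $\sqrt k$ in some trial.

\section{Asymptotic Properties}

We first record what subset search and screening achieve, and then state the lower bound.

\subsection{Subset Search and Marginal Screening}

Let $\mathcal B$ be a set of vectors with exactly $k$ nonzero entries. Assume that it contains all the vectors in (\ref{model}) and has $e^{o(n)}$ members with each support. For example, each coefficient may range over a grid of $p^{o(1)}$ values. By BSS we mean maximum likelihood over $\mathcal B$. By marginal screening, in the spirit of Fan and Lv (2008), we mean choosing the $k$ largest values of $\sum_i m(y_i)x_{ij}$.

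\begin{thm}\label{upper}
Suppose $R^2>0$ and $J<\infty$. The selected set $\widehat S$ satisfies $|\widehat S\cap S|/k\to1$ in probability
\begin{enumerate}
\item[(i)] for BSS, if $c>(1-\alpha)/J$;
\item[(ii)] for marginal screening, if $c>(2-2\alpha)/R^2$.
\end{enumerate}
\end{thm}

We claim no novelty for Theorem \ref{upper}. Part (i) uses the information density argument of Scarlett and Cevher (2017), and part (ii) is the standard analysis of thresholding. Short proofs are included for completeness.

\subsection{The Limit of Polynomial-Time Estimation}

A polynomial-time estimator may be randomized and may know $f$ and $k$. It reads its real inputs to polynomially many digits. We interpret $0/0$ as $0$.

\begin{thm}\label{main}
Assume Conjecture PC and Condition A, and let $cR^2<2-3\alpha$. Then every polynomial-time estimator satisfies
\[
\widehat\bb^{\,T}\bb\,/\,\|\widehat\bb\|\ \longrightarrow\ 0\quad\text{in probability.}
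\]
\end{thm}

The estimator need not be sparse. The conclusion gives $\|\widehat\bb-\bb\|^2\ge1-o_p(1)$, so the estimator does no better than $\mathbf 0$. Applied to the indicator of a selected set, it gives
\[
\frac{|\widehat S\cap S|}{|S|}\cdot\frac{|\widehat S\cap S|}{|\widehat S|}\ \longrightarrow\ 0\quad\text{in probability.}
\]
Thus an efficient selector that finds a fixed fraction of the active variables has false discovery proportion tending to one.

Let $c^*(\alpha)$ be the infimum of the values of $c$ at which some polynomial-time estimator has nonvanishing correlation with $\bb$. Under the assumptions of the two theorems,
\begin{equation}\label{sandwich}
\frac{2-3\alpha}{R^2}\le c^*(\alpha)\le\frac{2-2\alpha}{R^2},
\qquad\text{and hence}\qquad \lim_{\alpha\to0}c^*(\alpha)=\frac2{R^2}.
\end{equation}
Since $E\operatorname{var}(z\mid y)=1-R^2$, the Gaussian bound on entropy gives $J\ge-\frac12\log(1-R^2)>R^2/2$. The interval
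\begin{equation}\label{gap}
(1-\alpha)/J\ <\ c\ <\ (2-3\alpha)/R^2
\end{equation}
is therefore nonempty for all small $\alpha$. In this interval, BSS finds almost every active variable and all polynomial-time estimators fail.

It remains to check Condition A. Write $\theta(z)=a_0+az$, with $a_0$ and $a$ fixed. Up to constant factors, the derivative of $\log f(y\mid w)$ in $w$ is
\[
y-\theta,\qquad y-\frac{e^\theta}{1+e^\theta},\qquad ye^{-\theta}-1,\qquad \frac{y-e^\theta}{r+e^\theta},
\qquad \theta=\theta(w).
\]
These are, in order, the linear model, the logistic model, and the log-link gamma and negative binomial models, the last with shape $r$. At $w=z$, each expression has exponential tails uniformly in $z$. On a small fixed complex disc around $z$, its modulus is at most a constant times one plus its modulus at $z$. It is therefore $O(\log^2n)$ on the disc with probability $1-o(1/n)$, and Condition A holds with $A=3$. The same value works for the probit model, by the bound $\phi(\theta)/\Phi(\theta)\le C(1+|\theta|)$.

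\section{Numerical Results}

Table \ref{tab} evaluates the thresholds in closed form. For linear regression, $J=-\frac12\log(1-R^2)$. For logistic and probit regression with zero intercept, $R^2\to2/\pi$ and $J\to\log2$ as $a\to\infty$. The ratio column is the factor by which polynomial-time computation inflates the required sample size as $\alpha\to0$. In the linear model it is unbounded as $R^2\to1$.

\begin{table}[h]
\centering
\caption{Limiting values of $n/(k\log p)$ as $\alpha\to0$. The last column is the value of $\alpha$ below which the interval (\ref{gap}) is nonempty.}\label{tab}
\medskip
\begin{tabular}{lcccc}\hline
Model & BSS: $1/J$ & Polynomial time: $2/R^2$ & Ratio & $\alpha$\\ \hline
Linear, $R^2=0.50$ & 2.89 & 4.00 & 1.39 & 0.36\\
Linear, $R^2=0.90$ & 0.87 & 2.22 & 2.56 & 0.55\\
Linear, $R^2=0.99$ & 0.43 & 2.02 & 4.65 & 0.61\\
Binary, $a\to\infty$ & 1.44 & 3.14 & 2.18 & 0.52\\ \hline
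\end{tabular}
\end{table}

\section{Discussion}

Under Conjecture PC, the advantage of subset search over efficient methods persists with independent Gaussian predictors and a correctly specified likelihood. Smoothing or reparameterizing an information criterion cannot remove it. In the interval (\ref{gap}), any criterion whose global minimizer recovers the support is hard to minimize on typical data. For very sparse models with equal coefficients, marginal screening already has the best possible first-order sample size.

Three questions remain. The first is whether equal parts suffice in Conjecture PC; our use of the last inequality in (\ref{graded}) depends on the grading. The second is to close (\ref{sandwich}) for fixed $\alpha$. We expect the upper bound to be the truth, and the loss arises because the reduction hides about $k^{3/2}$ candidate columns instead of $k^{1+o(1)}$. The third is Poisson regression with the log link. There, rare large counts determine the linear predictor more precisely than Condition A allows.

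\appendix
\bigskip
\begin{center}{\Large APPENDIX: PROOFS}\end{center}

Below, $C$ denotes constants that do not depend on $p$.

\section{Proof of Theorem \ref{upper}}

(i) Fix $\rho_0>0$, and choose $J_1<J$ with $cJ_1>1-\alpha$. For $S_0\subset S$, let $f_{S_0}$ be the conditional density of $y$ given $\x_{S_0}$, and put $\rho=1-|S_0|/k$.

Suppose that the support of $\bb'\in\mathcal B$ meets $S$ exactly in $S_0$. Given the predictors in that support, $y$ has density $f_{S_0}$. Hence $\prod_i f(y_i\mid\x_i^T\bb')/f_{S_0}(y_i)$ has mean at most one. The number of candidates with a given $\rho\ge\rho_0$ is at most
\[
2^k\binom p{\rho k}e^{o(n)}\le\exp\{\rho n(1-\alpha)/c+o(n)\}.
\]
By Markov's inequality and a union bound, with probability tending to one all their log ratios are at most $\rho nJ_1$.

For the true $\bb$, the log ratio is a sum of $n$ independent copies of $\iota=\log\{f(y\mid z)/f_{S_0}(y)\}$. The active predictors are independent and exchangeable, so the increments in the chain rule for their mutual information with $y$ are nondecreasing. This gives $E\iota\ge\rho J$.

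Also $Ee^{-\iota}\le1$, and $\iota=\log(f/f_\emptyset)+\log(f_\emptyset/f_{S_0})$. The first term is integrable and its law does not depend on $S_0$ or $k$. The exponential of the second has mean at most one. The positive parts of $\iota$ are thus uniformly integrable. Truncate $\iota$ above at a large constant and apply Bernstein's inequality. The sum exceeds $\rho nJ_1$ except with probability $e^{-n/C}$, uniformly over $\rho\ge\rho_0$. There are only $2^k=e^{o(n)}$ sets $S_0$. So the true vector beats every candidate with $\rho\ge\rho_0$, and $\rho_0$ was arbitrary.

(ii) Divide the screening statistics by $\{\sum_im(y_i)^2\}^{1/2}$ and condition on all $(z_i,y_i)$. The inactive statistics are standard normal. Since $E\{m(y)z\}=R^2$, the active ones are normal with variance at most one and mean $\{1+o_p(1)\}\sqrt{cR^2\log p}$. Choose $c'$ with $1-\alpha<c'<cR^2/2$. Then $o_p(k)$ inactive statistics exceed $\sqrt{2c'\log p}$, and $o_p(k)$ active ones fall below it. \hfill$\square$

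\section{Proofs of the Lemmas}

\noindent\textit{Lemma \ref{component}.}
Put $q(z,y)=\phi(z)f(y\mid z)$ and $B=\log n$. Let $\mathcal G$ be the set of regular pairs with $|z|\le B-1$. Its complement has probability $o(1/n)$. For large $n$,
\begin{equation}\label{disc}
|q(w,y)/q(z,y)-1|\le1/5\qquad\text{if }(z,y)\in\mathcal G\text{ and }|w-z|\le4\eta B .
\end{equation}
Let $g,g'$ be independent standard normal variables. If $\zeta$ is within $\eta B$ of some $z$ with $(z,y)\in\mathcal G$, define
\[
\tilde q(\zeta,y)=E\{\operatorname{Re}q(\zeta+\mathrm i\eta g',y);\ |g'|\le B\}.
\]
Otherwise set $\tilde q=0$. By (\ref{disc}), $\tilde q\ge0$. Put $q^*(z,y)=E\{\tilde q(z+\eta g,y);\,|g|\le B\}$.

On $\mathcal G$, apply the mean value property over the disc $g^2+g'^2\le B^2$. It gives $|q^*-q|\le3e^{-B^2/2}q$. Off $\mathcal G$, the value $q^*(z,y)$ vanishes unless $z$ is within $2\eta B$ of some $z_0$ with $(z_0,y)\in\mathcal G$. In that case (\ref{disc}) at $z_0$ gives $q^*\le\frac32q$. Hence $\|q^*-q\|_1=o(1/n)$.

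It follows that $\tilde q$ has total mass $1+o(1/n)$, and that its full convolution with $N(0,\eta^2)$ is within $o(1/n)$ of $q$ in $L^1$. Normalizing $\tilde q$ gives the law of $(\zeta,\tilde y)$. Finally, $|\tilde m|\le\log n$, so
\[
E\tilde m(\tilde y)^2=E\{\tilde m(\tilde y)(\zeta+\eta g)\}=E\{\tilde m(y)z\}+o(1)
\le R\,\{E\tilde m(\tilde y)^2\}^{1/2}+o(1).
\]
This proves the last assertion. \hfill$\square$

\medskip\noindent\textit{Lemma \ref{sizes}.}
All $r_j$ lie in $[\sigma^2,1+\sigma^2]$, and we have $\sigma^{2T}=k^{-o(1)}$ and $(1+\sigma^2)^T\to1$. Therefore $\tau r_{j+1}^T\le b_j^2\le2\tau r_{j+1}^T$ and $r_j/r_{j+1}\le1+4\tau$. Since $T\tau\to0$,
\[
\tfrac12\tau r_j^T\le b_j^2\le2\tau r_j^T .
\]
This gives the bounds on $B_0$ and the first two bounds in (\ref{graded}). For the third, use $b_i^2=r_i-r_{i+1}$ to get
\[
\sum_{1\le i<j}b_i^2N_i\le2W\sum_{1\le i<j}r_i
\le\frac{4W}\tau\sum_{1\le i<j}r_i^{1-T}(r_i-r_{i+1})
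\le\frac{4W}\tau\int_{r_j}^\infty r^{1-T}dr=\frac{4W\,r_j^{2-T}}{\tau(T-2)},
\]
and multiply by $b_j^2/r_j^2\le2\tau r_j^{T-2}$.

The number $K$ and all part sizes equal $\tau^{-1}k^{o(1)}$, and $K_0=o(K)$. This gives the claims about $N$. Lastly,
\[
\Lambda\le\frac{K_0}{N_0}+\frac1W\sum_{j\ge1}\frac{r_j-r_{j+1}}{r_j}
\le k^{-\delta+o(1)}+\frac{\log(1/\eta^2)}W\le(\log N)^{-1/2}.
\]
\hfill$\square$

\medskip\noindent\textit{Lemma \ref{kernel}.}
Let $h$ be a polynomial of degree at most $M$ on $[-1,1]$, and zero elsewhere. The linear map $h\mapsto(\int x^lh\phi)_{l=0}^M$ is invertible, because its matrix is a positive definite Gram matrix. Choose $h$ so that $(1+h)\phi$ has the moments of $N(\mu,1)$ of orders $0,\dots,M$. Then $\sup|h|=O(\mu)$, so $\phi_\pm=(1\pm h)\phi$ are densities for small $\mu>0$.

The Taylor expansion of $\phi(\cdot-u)$ in $u$ through order $M$ has a remainder of $L^1$ norm at most $C|u|^{M+1}$. Substitute $u=sY$ and $u=sY'$ and take expectations. The polynomial terms agree, which proves the bound. \hfill$\square$

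\medskip\noindent\textit{Lemma \ref{padding}.}
Let $Q'$ be $Q$ conditioned on the stated event. Replacing $Q$ by $Q'$ in the sample costs at most $m_0\epsilon$ in total variation. Since $Q'\le2DP$, we can write $P=\pi Q'+(1-\pi)Q''$ with $\pi=1/(2D)$. Draw $H\sim\operatorname{Bin}(m_1,\pi)$. Its mean is at least $2m_0$, so $H<m_0$ has probability at most $e^{-m_0/4}$; in that case append anything. Otherwise append $H-m_0$ draws from $Q'$ and $m_1-H$ draws from $Q''$. \hfill$\square$

\section{Proof of Theorem \ref{main}}

Suppose the theorem fails. Then for some $\gamma\in(0,1)$, along a subsequence of $p$, a polynomial-time estimator achieves
\begin{equation}\label{success}
|\widehat\bb^{\,T}\bb|/\|\widehat\bb\|\ge\gamma
\end{equation}
with probability at least $\gamma$. We show that the test of Section 2.4 has level $o(1)$ and power at least $\gamma/2-o(1)$. By Lemma \ref{sizes}, this contradicts Conjecture PC.

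We work under $P_1$ until part (f). Let $\omega_j$ be the clique vertex in $V_j$. Let $\bt=(1+\sigma^2)\bz$ be assembled from the draws held by the clique vertices in the key parts. Then $(\bz,\y,\bu_0)$ has its surrogate law.

\medskip\noindent\textit{(a) Step 2 with Gaussian clique edges.}
Suppose first that $Y_{\omega'\omega}\sim N(\mu,1)$ on clique pairs. On all other pairs it is exactly $N(0,1)$. Condition on the clique and on all vectors generated before part $j$, and suppose the procedure has not stopped. By (\ref{update}), the vectors $\bv(\omega)$, $\omega\in V_j$, are independent and normal with covariance $(1-b_j^2/r_j)\I$. They have mean zero, except that $\bv(\omega_j)$ has mean
\[
\lambda_j\mu\Big\{\bt-\bar\bt-\sum_{1\le i<j}b_i\bv(\omega_i)\Big\}.
\]
This is the mean in (\ref{bridge}). Until it stops, Step 2 therefore agrees in law with the following \emph{reference process}. The vectors $\bv_j=\bv(\omega_j)$ follow (\ref{bridge}). Every other $\bv(\omega)$, $\omega\in V_j$, is $N\{\mathbf 0,(1-b_j^2/r_j)\I\}$, independently of all the rest.

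\medskip\noindent\textit{(b) Stopping is unlikely.}
We bound three contributions to $\lambda_j^2\|\bG_j\|$ in the reference process, using $\lambda_j^2\le C\tau$. Each bound holds for all $j$ simultaneously with probability tending to one.

For the key vertices we use the standard bound for an $s\times s'$ matrix with independent centered entries of modulus at most one. Its norm exceeds $C(\sqrt s+\sqrt{s'}+u)$ with probability at most $2e^{-u^2}$ (Vershynin, 2018, Theorem 4.4.5). Given $(\y,\bu_0)$, the key vectors of a block form such a matrix, scaled by $4\log n$. Different blocks use disjoint rows. The contribution is thus at most $C\tau N_0\log^2n=o(1)$.

For the clique vertices in the main parts, condition on $(\y,\bu_0,\bt)$. The matrix $(\bv_1,\dots,\bv_K)$ has independent Gaussian rows with covariance at most $\I$. Its mean is $(\bt-\bar\bt)(b_1,\dots,b_K)/r_1$. Since $K\le n$, its norm is at most $C\sqrt n\log n$. The contribution is at most $C\tau^2n\log^2n=k^{-2\delta+o(1)}$.

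For the remaining vertices, let $\mathbf G$ be a standard Gaussian matrix with $n$ rows. Chevet's inequality and Gaussian concentration give
\[
\|\mathbf G\operatorname{diag}(\mathbf a)\|\le\|\mathbf a\|_2+2\sqrt n\,\|\mathbf a\|_\infty
\]
except with probability $e^{-n/2}$. By (\ref{graded}), the contribution is at most
\[
\lambda_j^2\Big(2\sum_{1\le i<j}b_i^2N_i+32n\tau\Big)\le\frac{16W}{\mu^2(T-2)}+Cn\tau^2=o(1).
\]

Finally, $\lambda_j\|\w(\omega')\|$ is at most $C\sqrt\tau\,k^{1/4}\log n$ for key vertices and at most $C\tau\sqrt n\log n$ for main vertices. Both are $o(k^{-\delta/3})$. So the probability of stopping tends to zero.

\medskip\noindent\textit{(c) The actual clique edges.}
Change the clique variables from $N(\mu,1)$ to $\phi_+$ one at a time. The variable $Y_{\omega'\omega_j}$ affects the generated vectors only through $\bv(\omega_j)$. Whenever it is used, its coefficient vector has norm at most $k^{-\delta/3}$, and $\boldsymbol\xi(\omega_j)$ has covariance at least $\I/4$. Condition on the earlier vectors and on all other edge variables. Lemma \ref{kernel} bounds the change in total variation by $Ck^{-\delta(M+1)/3}\le Ck^{-3}$.

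There are at most $k^2$ clique pairs. So the joint law of the clique and all generated vectors is within $o(1)$ of the reference process. Parts (d) and (e) concern only these objects and later independent draws. We may therefore assume the reference process there.

\medskip\noindent\textit{(d) The inactive columns.}
Call the known columns and the columns of $\omega_1,\dots,\omega_K$ \emph{active}. Their positions after shuffling define $S$, and hence $\bb$.

In Step 3, write $\epsilon_j=b_j^2/r_j\le8\tau$. The event $\|\bv\|^2\ge(1-\epsilon_j)(n-\sqrt n\log n)$ has $Q$-probability at least $1-e^{-(\log n)^2/4}$. On this event,
\[
\log\frac{dQ}{dP}=-\frac n2\log(1-\epsilon_j)-\frac{\epsilon_j\|\bv\|^2}{2(1-\epsilon_j)}
\le n\epsilon_j^2+\epsilon_j\sqrt n\log n=o(1).
\]
Lemma \ref{padding} thus applies with $D=2$, and its errors sum to $o(1)$ over $j$. Expanding a standard normal $\bv$ gives independent $N(\bk/\sqrt k,\I)$ columns. Up to order and a total variation error $o(1)$, the inactive candidates after Step 3 are therefore i.i.d.\ from this law, given $\bz$, $\y$ and the active columns. We assume from now on that this holds exactly. Their number is
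\[
m_0=8\sum_{j\ge1}N_jB_j\le32WkK=k^{3/2+\delta+o(1)}.
\]

We next need three estimates. By Lemma \ref{component} and Hoeffding's inequality, with probability tending to one,
\begin{equation}\label{typical}
\|\tm\|^2\le n\{R^2+o(1)\},\qquad \big|\e^T\bz-\|\tm\|\big|\le\log^2n .
\end{equation}
For the third, note that in each row $u_0\mid(\zeta,y)\sim N\{b_0\zeta,\,1-b_0^2(1-\eta^2)\}$. With probability tending to one, $|u_0|\le\log n$ in every row. This likelihood then varies by a factor $1+O(b_0\log^2n)$ over $|\zeta|\le\log n$. Hence $E(\zeta\mid y,u_0)-\tilde m(y)=O(b_0\log^3n)$, and the same bound holds for each entry of $\bk-\tm$. Let $\mathbf d$ be the component of $\bk/\sqrt k$ orthogonal to $\e$. We conclude that
\[
\|\mathbf d\|\le C\sqrt{n/k}\;b_0\log^3n=k^{-\delta/2+o(1)}.
\]

Now consider Step 4(c). Under $Q$, the component $s=\e^T\x$ is central, and $\mathbf d^T\x\le1$ except with probability $\exp(-k^{\delta/2})$. On that event,
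\[
\frac{dQ}{dP}(\x)\le2\exp(\bar ss-\bar s^2/2+\mathbf d^T\x)\le D .
\]
By (\ref{typical}), $\bar s^2\le\{cR^2+o(1)\}\log p\le2\log p$. Therefore
\begin{equation}\label{budget}
4Dm_0\le p^{\,cR^2/2+\sqrt{8\delta}+3\alpha/2+\delta+o(1)}\le p^{1-\varepsilon/2}\le p-k .
\end{equation}
This is where the hypothesis on $c$ enters. By Lemma \ref{padding}, the $p-k$ inactive columns are within total variation $o(1)$ of independent standard normal columns. This holds conditionally on the active columns and on any $(\bz,\y,\bu_0)$ satisfying the three estimates.

\medskip\noindent\textit{(e) The active columns.}
By (\ref{bridge}), the active columns after Step 3 have exactly the law (\ref{surrogate}) given $(\bz,\y)$. Under this law the columns are exchangeable. Their components along $\e$ are independent of their components orthogonal to $\e$, since the rows share one covariance matrix and $\e$ depends only on $\y$. Step 4 changes only the components along $\e$.

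Let $\mathcal F$ be generated by the clique and the vectors from Steps 1--3. Let $\ell^*$ be the integer nearest to $\e^T\bz$. By (\ref{typical}), it is among the values tried. Consider one trial with $\ell=\ell^*$.

The expected number of noncentral values in Step 4(a) is at most $2k^{1-2\delta}$. The trial is thus void at that point with probability at most $2k^{-\delta}$. For the analysis only, on this event assign the $k$ drawn values directly to the active columns. Off this event, the $k-B_0$ discarded values are replaced, in Step 4(b), by the same number of independent central values on the active candidates. In both cases the active components along $\e$ are, up to order, an i.i.d.\ $N(\ell^*/\sqrt k,1)$ sample given $\mathcal F$.

Let $Z$ be their sum divided by $\sqrt k$. Their deviations from their average already have the law required by (\ref{surrogate}), and they are independent of $Z$. The only discrepancy is that $Z\sim N(\ell^*,1)$, whereas (\ref{surrogate}) requires $N(\e^T\bz,\eta^2)$. Let $\psi$ be the ratio of the second density to the first, evaluated at $Z$. Then
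\[
E(\psi\mid\mathcal F)=1,\qquad
0\le\psi\le\frac1\eta\exp\Big\{\frac{(\e^T\bz-\ell^*)^2}{2(1-\eta^2)}\Big\}\le\frac2\eta .
\]

Reweight the probability measure by $\psi$. This preserves the law of $\mathcal F$ and the conditional statement in (d). By exchangeability of the orthogonal components, the active columns now have the law (\ref{surrogate}) up to order. So the reweighted law of $(\mathbf X,\y,S)$ is within $o(1)$ of the surrogate model, and hence of the true model. The void event in Step 4(a) has reweighted probability at most $4k^{-\delta}/\eta=o(1)$.

Let $\mathcal E$ be the event that the trial is not void and (\ref{success}) holds. We have shown that $E(\psi1_{\mathcal E})\ge\gamma-o(1)$. The variable $E(\psi1_{\mathcal E}\mid\mathcal F)$ lies in $[0,1]$, so it is at least $\gamma/2$ with probability at least $\gamma/2-o(1)$. When this happens, $P(\mathcal E\mid\mathcal F)\ge\eta\gamma/4$. The $n$ trials are independent given $\mathcal F$, and $n\eta\to\infty$. Hence some trial satisfies (\ref{success}) with probability at least $\gamma/2-o(1)$.

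\medskip\noindent\textit{(f) Power and level.}
In a trial satisfying (\ref{success}), apply the Cauchy--Schwarz inequality within each active group, and then across the groups with $\omega_j\in\mathcal V$. This gives
\[
\gamma\le b_0+\frac\gamma2\sum_{j:\,\omega_j\notin\mathcal V}b_j^2+\Big(\sum_{j:\,\omega_j\in\mathcal V}b_j^2\Big)^{1/2}.
\]
Since $b_0\to0$ and $b_j^2\le4\tau$, the set $\mathcal V$ contains at least $\gamma^2k^{1/2+\delta}/20$ clique vertices. Its signed adjacency matrix then has norm greater than $\sqrt k$, and the test rejects.

Under either hypothesis, $|\mathcal V|\le v_0=4/(\gamma^2\min_jb_j^2)=k^{1/2+\delta+o(1)}$. Under $P_0$, apply the matrix bound from (b) to the upper triangle of each fixed vertex set of size at most $v_0$. Take a union bound over these sets. With probability tending to one, all their signed adjacency matrices have norm at most $C\sqrt{v_0\log N}=o(\sqrt k)$. So the level tends to zero.

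\medskip\noindent\textit{(g) Size of the test.}
All sampling can be done before the graph is seen. This includes Step 1, the padding lists, the standard normal vectors, and one draw from each of $\phi_\pm$ for every pair of vertices. By averaging, these polynomially many values can be fixed without lowering the difference between power and level. What remains is arithmetic, matrix norms, square roots of matrices bounded below by $\I/4$, and polynomially many calls to the estimator.

Each of the $K$ stages magnifies numerical error by at most a polynomial factor, so polynomially many digits suffice. The comparisons used in the proof all hold with slack. Under the reweighted law the design is within $o(1)$ of Gaussian, so the digits read by the estimator are correct with probability $1-o(1)$. Since $p$ is polynomial in $N$, the test has circuits of size polynomial in $N$. This completes the proof. \hfill$\square$

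\begin{thebibliography}{99}\small
\bibitem{av} Arpino, G. and Venkataramanan, R. (2023). Statistical-computational tradeoffs in mixed sparse linear regression. \emph{Conference on Learning Theory}.
\bibitem{fp} Bandeira, A.~S., El Alaoui, A., Hopkins, S.~B., Schramm, T., Wein, A.~S. and Zadik, I. (2022). The Franz--Parisi criterion and computational trade-offs in high dimensional statistics. \emph{Advances in Neural Information Processing Systems}.
\bibitem{bb} Brennan, M. and Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. arXiv:2005.08099.
\bibitem{bdt} Buhai, R.-D., Ding, J. and Tiegel, S. (2024). Computational-statistical gaps for improper learning in sparse linear regression. arXiv:2402.14103.
\bibitem{fl} Fan, J. and Li, R. (2001). Variable selection via nonconcave penalized likelihood and its oracle properties. \emph{J. Amer. Statist. Assoc.} 96, 1348--1360.
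\bibitem{flv} Fan, J. and Lv, J. (2008). Sure independence screening for ultrahigh dimensional feature space. \emph{J. Roy. Statist. Soc. B} 70, 849--911.
\bibitem{gz} Gamarnik, D. and Zadik, I. (2017). High-dimensional regression with binary coefficients. Estimating squared error and a phase transition. arXiv:1701.04455.
\bibitem{gvv} Gupte, A., Vafa, N. and Vaikuntanathan, V. (2024). Sparse linear regression and lattice problems. arXiv:2402.14645.
\bibitem{mw} Ma, Z. and Wu, Y. (2015). Computational barriers in minimax submatrix detection. \emph{Ann. Statist.} 43, 1089--1116.
\bibitem{rxz} Reeves, G., Xu, J. and Zadik, I. (2019). The all-or-nothing phenomenon in sparse linear regression. arXiv:1903.05046.
\bibitem{sc} Scarlett, J. and Cevher, V. (2017). Limits on support recovery with probabilistic models: an information-theoretic framework. \emph{IEEE Trans. Inform. Theory} 63, 593--620.
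\bibitem{su} Su, X., Fan, J., Levine, R.~A., Nunn, M.~E. and Tsai, C.-L. (2016). Sparse estimation of generalized linear models (GLM) via approximated information criteria. arXiv preprint.
\bibitem{ti} Tibshirani, R. (1996). Regression shrinkage and selection via the lasso. \emph{J. Roy. Statist. Soc. B} 58, 267--288.
\bibitem{ve} Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.
\bibitem{wa} Wainwright, M.~J. (2009). Sharp thresholds for high-dimensional and noisy sparsity recovery using $\ell_1$-constrained quadratic programming (Lasso). \emph{IEEE Trans. Inform. Theory} 55, 2183--2202.
\bibitem{zwj} Zhang, Y., Wainwright, M.~J. and Jordan, M.~I. (2014). Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. arXiv:1402.1918.
\end{thebibliography}

\end{document}
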